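\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Vol}{\operatorname{Vol}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}

\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{An existence theorem for hypersurfaces of contact type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 57R17. Secondary: 53D35.}
\keywords{contact type hypersurfaces, weak fillings, $h$-principle}

\begin{abstract}
Let $W$ be a compact domain in a symplectic manifold of dimension $2n\geq 6$, built from handles of index at most $2n-3$. We prove that $W$ is isotopic to a domain with weakly convex boundary, and that it is isotopic to a Liouville domain if and only if the symplectic form is exact on $\partial W$. In particular, every closed simply connected hypersurface of $\R^{2n}$ is isotopic to one of restricted contact type, and every closed symplectic manifold of dimension at least $6$ contains a weakly concave neighborhood of a $2$-complex. The handles used in the proof are attached along overtwisted contact submanifolds of codimension $2$.
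\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Fillable contact structures arise on the boundaries of convex domains in symplectic manifolds. It is natural to ask which domains can be made convex by a smooth isotopy. Already in $\R^{2n}$ this amounts to asking which hypersurfaces can be of contact type. We first fix the terminology. A \emph{domain} is a compact submanifold of codimension $0$ with smooth boundary, and isotopies are smooth and ambient.

\begin{definition}
Let $W$ be a domain in a symplectic manifold $(X^{2n},\omega)$.
\begin{enumerate}
\item $W$ is \emph{convex}, and $\partial W$ is of \emph{contact type}, if near $\partial W$ there is a primitive $\lambda$ of $\omega$ whose Liouville field points transversely out of $W$.
\item $W$ is a \emph{Liouville domain} if $\lambda$ can be defined on all of $W$. If it can be defined on all of $X$, then $\partial W$ is of \emph{restricted contact type}.
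\item $W$ is \emph{weakly convex} if $\partial W$ has a positive contact form $\alpha$ with $\alpha\wedge(\omega+\tau\,d\alpha)^{n-1}>0$ for all $\tau\geq 0$. The complement is then called \emph{weakly concave}.
\end{enumerate}
\end{definition}

The third notion is the weak filling condition of Massot, Niederkr\"uger and Wendl. It is equivalent to strict pseudoconvexity for some almost complex structure tamed by $\omega$ \cite[Theorem D]{MNW}.

The known existence results for convex domains inside a given symplectic manifold use handles with isotropic cores \cite{We91}, and so they stop at the middle dimension. The sharpest ones are the embedding theorem for flexible Weinstein domains of Eliashberg and Murphy \cite{EM13}, and its application by Cieliebak and Eliashberg to the domains of $\C^n$, $n\geq 3$, that have handles of index at most $n$ \cite{CE15}. Liouville domains with homology above the middle dimension do exist \cite{Mc91,MNW}, but these are special constructions, made without reference to an ambient manifold. To our knowledge, no Liouville domain in $\R^{2n}$ with such homology has appeared in the literature. In dimension $4$ there are strong restrictions: no Brieskorn homology sphere is of contact type in $\R^4$ \cite{MT22}.

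We show that in higher dimensions the middle dimension plays no role, and that flexibility persists down to codimension $3$. A domain $W^{2n}$, $n\geq 3$, has a decomposition with handles of index at most $2n-3$ exactly when the pair $(W,\partial W)$ is $2$-connected \cite[Theorem 3]{Wa71}. Our main results are

\begin{theorem}\label{thm:weak}
Let $(X,\omega)$ be a symplectic manifold of dimension $2n\geq 6$, and let $W\subset X$ be a connected domain with non-empty boundary such that $(W,\partial W)$ is $2$-connected. For every $\epsilon>0$, $W$ is isotopic to a weakly convex domain $W'\subset\Int W$ with $\Vol(W\setminus W')<\epsilon$.
\end{theorem}

\begin{theorem}\label{thm:exact}
Under the same hypotheses, the following are equivalent:
\begin{enumerate}
\item $\omega$ is exact on $\partial W$;
\item $W$ is isotopic to a convex domain;
\item $W$ is isotopic to a Liouville domain.
\end{enumerate}
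Moreover, if $\lambda$ is any primitive of $\omega$ on $W$, the domain $W'$ of Theorem \ref{thm:weak} can be chosen to be a Liouville domain for a form $\lambda+df$.
\end{theorem}

Theorem \ref{thm:exact} is false if handles of index $2n-2$ are allowed; see Section \ref{sect:remarks}. In Euclidean space it gives

\begin{corollary}\label{coro:hyper}
For $n\geq 3$, every closed simply connected hypersurface of $\R^{2n}$ is isotopic to a hypersurface of restricted contact type.
\end{corollary}

For $n=3$ this can be read off from \cite{EM13,CE15}. For larger $n$ many of the resulting contact structures lie outside Weinstein geometry.

\begin{corollary}\label{coro:stein}
Let $W\subset\R^{2n}$ be as in Theorem \ref{thm:weak}. Then $\partial W$ is isotopic to a hypersurface of restricted contact type all of whose Liouville fillings have the integral homology of $W$. In particular, for $n<k\leq 2n-3$ the manifold $S^k\times S^{2n-k-1}$ embeds in $\R^{2n}$ as a hypersurface of restricted contact type that is not Stein fillable.
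\end{corollary}

Donaldson's divisors split a closed integral symplectic manifold into a Weinstein domain and a concave neighborhood of a submanifold of codimension $2$ \cite{Gi17}. Theorem \ref{thm:weak} produces weakly concave pieces of homotopy \emph{dimension} $2$, with no assumption on $[\omega]$.

\begin{corollary}\label{coro:caps}
Every closed connected symplectic manifold $X$ of dimension $2n\geq 6$ contains a weakly concave domain, of arbitrarily small volume, made of handles of index at most $2$. If $\pi_1(X)=1$ and $H_2(X)\cong\Z$, it can be taken to be a disk bundle over $S^2$.
\end{corollary}

The starting point is the paper of Presas \cite{Pr07}. There, an overtwisted contact submanifold $N$ of codimension $2$ is used to build a plastikstufe, and hence an obstruction to fillings \cite{Ni06}. This needs a modification of the ambient manifold. Thin neighborhoods of $N$ are in fact tight \cite{HMP}, although thick ones are overtwisted \cite{CMP}. We use such submanifolds for the opposite purpose. Since $N$ is overtwisted, the $h$-principle of \cite{EM23} provides Liouville cobordisms $H$ of arbitrary topology that start at $N$. Since a thin neighborhood of $N$ fits into any contact manifold, the product of $H$ with a small disk can be attached to any convex boundary. A twisting argument then places $H$ inside $X$.

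Several ingredients are borrowed. Handles of product type appear in \cite{MNW}, and the gain in flexibility from a disk factor is the theme of \cite{EOY}. The twisting is that of Nash \cite{Na54}, in the symplectic form used by Gromov \cite[Section 3.4]{Gr86}. The passage from weak to strong convexity in a long collar is a localized version of the collar argument of \cite{MNW}. The homology computation in Corollary \ref{coro:stein} follows \cite{OV12}.

Section \ref{sect:review} states the $h$-principles that we need. Section \ref{sect:twist} contains the twisting argument. In Section \ref{sect:handles} we attach one handle to a convex boundary, and in Section \ref{sect:local} we make a weakly convex boundary convex near an attaching sphere. The main results are proved in Section \ref{sect:proof}. Section \ref{sect:remarks} discusses sharpness and the case that remains open.

\section{Review of some $h$-principles.}\label{sect:review}

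On $\C$ we use the coordinate $y$, the function $\rho=|y|^2/2$ and the form $\lambda_0=\rho\,d\theta$. The disk of radius $\delta$ is $D(\delta)$.

\subsection{Open manifolds.}
The first two statements are due to Gromov. See \cite[Sections 4.4, 4.5 and 7.2]{EMi}, including the relative and parametric versions given there.

\begin{theorem}[directed embeddings]\label{thm:directed}
Let $Q\subset M$ be a compact $q$-dimensional submanifold of positive codimension, $A\subset Q$ a closed set, and $K\subset Q$ a polyhedron of positive codimension. Let $\mathcal A$ be an open subset of the bundle of $q$-planes in $TM$. Suppose that $TQ$ is homotopic, through plane fields along $Q$ that are fixed near $A$, to a plane field with values in $\mathcal A$. Then, after a $C^0$-small isotopy fixed near $A$, the tangent planes of $Q$ belong to $\mathcal A$ near $A\cup K$.
\end{theorem}

\begin{theorem}\label{thm: open}
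Let $H$ be a compact connected cobordism with $\partial_+H\neq\emptyset$. Let $\mu_0,\mu_1$ be $1$-forms on $H$ that agree near $\partial_-H$. Suppose that $d\mu_0$ and $d\mu_1$ are homotopic through non-degenerate $2$-forms, relative to a neighborhood of $\partial_-H$. Then $\mu_0$ and $\mu_1$ are joined by a path $\mu_s$, constant near $\partial_-H$, with every $d\mu_s$ symplectic.
\end{theorem}

\subsection{Overtwisted structures.}
The word overtwisted is used in the sense of \cite{BEM}.

\begin{theorem}[\cite{BEM}]\label{thm:bem}
Every almost contact structure on a closed manifold of dimension at least $3$ is homotopic to an overtwisted contact structure.
\end{theorem}

A \emph{formal isocontact embedding} of $(N,\xi_N)$ in $(M,\xi)$ is an embedding $f$ together with a homotopy of monomorphisms covering $f$. The homotopy goes from $df$ to a monomorphism $F$ that satisfies $F^{-1}(\xi)=\xi_N$ and is conformally symplectic on $\xi_N$.

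\begin{theorem}[Theorem 2 in \cite{CPP}]\label{thm:cpp}
If $\dim M=\dim N+2\geq 5$, every formal isocontact embedding of $N$ in $M$ can be deformed, through formal isocontact embeddings, to an isocontact embedding.
\end{theorem}

\begin{theorem}[Theorem 1.1 in \cite{EM23}]\label{thm:em}
Let $H$ be a compact connected cobordism of even dimension at least $4$ between non-empty closed overtwisted contact manifolds $(\partial_\pm H,\xi_\pm)$. Let $\eta$ be a non-degenerate $2$-form on $H$ which near $\partial_\pm H$ is the symplectization form of $\xi_\pm$. Then there is a $1$-form $\mu$ on $H$ such that:
\begin{itemize}
\item $d\mu$ is symplectic and $\ker(\mu|_{\partial_\pm H})=\xi_\pm$;
\item the Liouville field of $\mu$ points in along $\partial_-H$ and out along $\partial_+H$;
\item $d\mu$ is homotopic to $\eta$ through non-degenerate forms that are fixed along $\partial H$ up to a positive factor.
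\end{itemize}
\end{theorem}

\subsection{Two elementary facts.}
Let $Y$ be an oriented manifold of dimension $2m-1$, with a $1$-form $\alpha$ and a $2$-form $\omega$. We call $(\alpha,\omega)$ a \emph{dominated pair} if
$$\alpha\wedge(a\,\omega+b\,d\alpha)^{m-1}>0\qquad\text{for all } a,b\geq 0,\ (a,b)\neq(0,0).$$
We may restrict to $a+b=1$, so this is an open condition on the pointwise values of $\alpha$, $d\alpha$ and $\omega$. If $\alpha$ is a positive contact form and $\ker\alpha$ has a complex structure tamed by both $\omega$ and $d\alpha$, then the pair is dominated. Conversely, such a complex structure exists on a weakly convex boundary \cite[Theorem D]{MNW}.

\begin{lemma}\label{lem:frames}
Let $Y$ be a Riemannian manifold of dimension $2n-1$ with a unit vector field $R$ and an orthogonal complex structure $J$ on $\xi=R^\perp$. Let $U\subset Y$ be an open set that retracts by deformation to a complex of dimension at most $2n-3$. Let $(e_1,e_2)$ be an orthonormal $2$-frame along a submanifold of $U$, and suppose that $e_2$ extends to a unit vector field on $U$. Then $(e_1,e_2)$ is homotopic through orthonormal frames to a frame $(e,Je)$ with $e\in\xi$.
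\end{lemma}
\noindent{\bf Proof.}
The sphere $S^{2n-2}$ is $(2n-3)$-connected, so $e_2$ is homotopic to $R$ over $U$. By homotopy lifting, $(e_1,e_2)$ is homotopic to a frame $(e,R)$, and $e\in\xi$. Now rotate $R$ to $Je$. \hfill$\Box$

\section{Twisting symplectic submanifolds.}\label{sect:twist}

Let $Q$ be a compact manifold of dimension $2n-2$, possibly with boundary and corners. Let $e:Q\to X$ be a symplectic embedding with trivial normal bundle. By the symplectic neighborhood theorem, for small $\delta$ it extends to a symplectic embedding
$$E:\big(Q\times D(\delta),\,e^*\omega+d\lambda_0\big)\to(X,\omega).$$
We may prescribe $E$ near a collar in $Q$, provided that the prescribed normal framing extends over $Q$. If $\lambda$ is a primitive of $\omega$ near $e(Q)$, then
\begin{equation}\label{eq:prim}
E^*\lambda=e^*\lambda+\lambda_0+dU,\qquad U|_{Q\times\{0\}}=0,
\end{equation}
because $E^*\lambda-e^*\lambda-\lambda_0$ is closed and restricts to zero on $Q\times\{0\}$.

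The next result says that the embedding can follow any exact deformation of the symplectic form of $Q$. The deformation need not vanish at the boundary, and it may increase the volume as much as we like.

\begin{proposition}\label{propo:twist}
Let $A\subset Q$ be closed. Let $\gamma_s$, $s\in[0,1]$, be a smooth path of $1$-forms that vanish on a fixed neighborhood of $A$. Suppose that $\gamma_0=0$ and that $e^*\omega+d\gamma_s$ is symplectic for all $s$. Then there is an arbitrarily $C^0$-small isotopy, fixed near $A$, from $e$ to an embedding $e'$ with
$$e'^*\omega=e^*\omega+d\gamma_1.$$
If $\lambda$ is a primitive of $\omega$ near $e(Q)$, then $e'^*\lambda=e^*\lambda+\gamma_1+du$, where $u=0$ near $A$.
\end{proposition}
\noindent{\bf Proof.}
We first add a single form $a^2dg$, where $a$ and $g$ are smooth real functions and $a=0$ near $A$. For large $K$ put
$$e'(x)=E\Big(x,\sqrt{2/K}\;a(x)\,e^{iKg(x)}\Big).$$
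This is the graph of a small function. So it is an embedding, and it is joined to $e$ by a $C^0$-small isotopy fixed near $A$. The function pulls $\lambda_0$ back to $a^2dg$. Hence $e'^*\omega=e^*\omega+d(a^2dg)$, and by (\ref{eq:prim}) we have $e'^*\lambda=e^*\lambda+a^2dg+du$ with $u=0$ near $A$. If $e'^*\omega$ is symplectic, the operation can be repeated, since the normal bundle of $e'$ is still trivial.

It remains to write $\gamma_1$ as a finite sum of forms $a^2dg$, in such a way that each partial sum $\gamma$ makes $e^*\omega+d\gamma$ symplectic. Choose an embedding $(x_1,\dots,x_L):Q\to\R^L$ and a right inverse of the bundle map $Q\times\R^L\to T^*Q$, $b\mapsto\sum b_l\,dx_l$. This writes every $1$-form as $\beta=\sum b_l\,dx_l$, where the $b_l$ are supported in the support of $\beta$ and $\|b_l\|_{C^1}\leq C\|\beta\|_{C^1}$. Fix a function $\chi$ that is $0$ near $A$ and is $1$ on a neighborhood of the supports of all the $\gamma_s$.

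Subdivide $[0,1]$ finely, and let $\beta=\gamma_{s_{j+1}}-\gamma_{s_j}$ be one of the increments. Choose a small constant $c>\max_l\|b_l\|_{C^0}$. Then
$$b_l\,dx_l=(c\chi^2+b_l)\,dx_l+c\chi^2\,d(-x_l).$$
Both coefficients are squares of smooth functions that vanish near $A$. For the first one, note that it is positive near the support of $b_l$ and equals $c\chi^2$ off that support. The $2L$ terms so obtained tend to $0$ in $C^1$ with the mesh of the subdivision. Hence every partial sum is $C^1$-close to some $\gamma_s$, and the corresponding $2$-form is symplectic. \hfill$\Box$

\section{Convex handles.}\label{sect:handles}

A \emph{core disk} for a domain $W_0\subset X$ is an embedded disk $\Delta$ that meets $W_0$ exactly along $\partial\Delta\subset\partial W_0$, transversely to $\partial W_0$. We write $W_0\cup h(\Delta)$ for the domain obtained by adding a thin handle with core $\Delta$. It is well defined up to isotopy.

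\begin{proposition}\label{propo:handle}
Let $n\geq 3$, and let $\Delta$ be a core disk for $W_0$ of dimension $k$, where $1\leq k\leq 2n-3$. Let $B$ be an open neighborhood of $\Delta$. Let $\lambda$ be a primitive of $\omega$ on $B$ whose Liouville field $Z$ points transversely out of $W_0$ along $B\cap\partial W_0$. Then there are a domain $W_1$ and a function $f\in C_c^\infty(B)$ vanishing near $W_0$ such that:
\begin{enumerate}
\item $W_1$ is obtained from $W_0\cup h(\Delta)$ by an isotopy with compact support in $B$;
\item the Liouville field of $\lambda+df$ points transversely out of $W_1$ along $B\cap\partial W_1$.
\end{enumerate}
\end{proposition}
\noindent{\bf Proof.}
Put $m=2n-2-k\geq 1$. Choose a handle $D^k\times D^{m+2}\subset B$ with core $\Delta$, and let $U\subset\partial W_0$ be the interior of its attaching region $S^{k-1}\times D^{m+2}$. The form $\alpha=\lambda|_U$ is a contact form. Let $S^m\subset D^{m+1}\times\{0\}\subset D^{m+2}$ be the sphere of radius $1/2$. Define
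$$H=(D^k\times S^m)\setminus(\text{an open ball in the interior}),\qquad N=S^{k-1}\times S^m.$$
Then $H$ is a connected submanifold of codimension $2$ with trivial normal bundle. It is a cobordism from $\partial_-H=N\subset U$ to a sphere $\partial_+H$. It consists of a collar of $N$ and one $k$-handle, whose core $D^k\times\{\mathrm{pt}\}$ is parallel to $\Delta$. Therefore
\begin{equation}\label{eq:type}
W_0\cup(\text{a thin tubular neighborhood of }H)\quad\text{is isotopic to}\quad W_0\cup h(\Delta).
\end{equation}
We now move $H$ by isotopies in $B$ that keep $N$ in $U$ and keep $H\setminus N$ outside $W_0$. They preserve (\ref{eq:type}).

\medskip\noindent\emph{Step 1: $N$ becomes an overtwisted contact submanifold.}
Let $R$ be the Reeb field of $\alpha$, and let $J$ be a complex structure on $\ker\alpha$ compatible with $d\alpha$. The normal bundle of $N$ in $U$ is framed by the radial direction of $D^{m+1}$ and the last coordinate direction of $D^{m+2}$. The second vector is defined on all of $U$. By Lemma \ref{lem:frames}, this frame is homotopic to a frame $(e,Je)$ in $\ker\alpha$.

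Take orthogonal complements. We get a homotopy of monomorphisms $TN\to TU$ from the inclusion to one whose image is the sum of $\R R$ and a complex hyperplane of $\ker\alpha$. This induces an almost contact structure on $N$. By Theorem \ref{thm:bem} it is homotopic to an overtwisted contact structure, and so we have a formal isocontact embedding of an overtwisted manifold in $U$.

By Theorem \ref{thm:cpp}, after an isotopy in $U$ the submanifold $N$ is contact and overtwisted. Its symplectic normal orientation agrees with the one given by the frame, since both are carried along by the homotopies. Extend the isotopy to $H$, and make $H$ tangent to $Z$ on a closed collar $A$ of $N$. On $A$ we have $\lambda|_H=e^s\alpha_N$, where $\alpha_N=\alpha|_N$ and $s$ is the flow time of $Z$. In particular $A$ is symplectic.

\medskip\noindent\emph{Step 2: $H$ becomes symplectic.}
Now let $J$ be an $\omega$-compatible almost complex structure on $B$ that preserves $TH$ near $A$. Choose an oriented orthonormal normal frame $(e_1,e_2)$ of $H$. Near $A$ it satisfies $e_2=Je_1$.

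Frames of the form $(e,Je)$ make up a section $S^{2n-1}\subset V_2(\R^{2n})$ of the fibration $V_2(\R^{2n})\to S^{2n-1}$, whose fiber is $S^{2n-2}$. Hence the pair $(V_2(\R^{2n}),S^{2n-1})$ is $(2n-3)$-connected. Up to homotopy, $H$ is obtained from $A$ by adding one cell of dimension $k\leq 2n-3$. So $(e_1,e_2)$ is homotopic, relative to a neighborhood of $A$, to a frame $(e,Je)$. Equivalently, $TH$ is homotopic to a field of complex, and so symplectic, hyperplanes.

The core of the $k$-handle of $H$ has positive codimension in $H$. By Theorem \ref{thm:directed} we may assume that $H$ is symplectic near the union of $A$ and this core. Shrinking $H$ into that neighborhood, we get that all of $H$ is symplectic.

\medskip\noindent\emph{Step 3: $H$ becomes a Liouville cobordism.}
The form $\omega|_H$ induces an almost contact structure on $\partial_+H$. Choose an overtwisted contact structure in its homotopy class. Deform $\omega|_H$ near $\partial_+H$, through non-degenerate forms, to the corresponding symplectization form. Theorem \ref{thm:em} gives a Liouville cobordism structure $\lambda_H$ on $H$.

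We have $\lambda_H|_N=g\alpha_N$ for a positive function $g$. Multiply $\lambda_H$ by a constant so that $g>1$, and glue to the negative end the piece $\{0\leq s\leq\log g\}$ of the symplectization of $N$. After this we may assume that $\lambda_H=\lambda|_H$ near $N$. The forms $d\lambda_H$ and $\omega|_H$ are then homotopic through non-degenerate forms relative to a neighborhood of $N$.

By Theorem \ref{thm: open} there is a path $\mu_s$ from $\lambda|_H$ to $\lambda_H$, constant near $N$, with $d\mu_s$ symplectic. Apply Proposition \ref{propo:twist} to $\gamma_s=\mu_s-\mu_0$. After a $C^0$-small isotopy fixed near $N$, we obtain
$$\lambda|_H=\lambda_H+du,\qquad u=0\text{ near }N.$$

\medskip\noindent\emph{Step 4: thickening.}
Prolong $H$ slightly at both ends, along $Z$ at the negative end, and call the result $H^+$. Fix a trivialization of its normal bundle. By the contact neighborhood theorem there is an embedding $\psi:N\times D(\delta)\to U$, inducing this trivialization along $N$, with
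$$\psi^*\alpha=e^{\varphi}(\alpha_N+\lambda_0),\qquad \varphi|_{N\times\{0\}}=0.$$
Let $Z^t$ denote the flow of $Z$. For $x\in N$ and small $|s|$ and $|y|$, put $y'=e^{-s/2}y$ and
$$E(s,x,y)=Z^{\,s-\varphi(x,y')}\big(\psi(x,y')\big).$$
Then $E^*\lambda=e^s\alpha_N+\lambda_0$. Shrinking $\delta$, extend $E$ to a symplectic embedding of $H^+\times D(\delta)$ in $B$. As in (\ref{eq:prim}),
$$E^*\lambda=\lambda_H+\lambda_0+dV.$$
Here $V$ extends $u$, and it vanishes over a neighborhood in $H^+$ of the part of $H^+$ that lies in $W_0$. For small $\delta$, the support of $V$ is therefore disjoint from $W_0$.

Let $f$ be $-V$ multiplied by a cut-off function that equals $1$ near $H$. Near $W_0$ the Liouville field of $\lambda+df$ is $Z$. Near $H$ it is $Z_H+\rho\,\partial_\rho$, where $Z_H$ is the Liouville field of $\lambda_H$.

For $\delta'\ll\delta$, consider the union of $W_0$ with the thickening by $D(\delta')$ of the part of $H^+$ below $\partial_+H$. Its boundary in $B$ has three faces, contained in
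$$\partial W_0,\qquad H^+\times\partial D(\delta'),\qquad \partial_+H\times D(\delta').$$
The Liouville field of $\lambda+df$ points transversely outwards along each of them. Near a corner both adjacent faces are graphs along the flow lines, so the corner can be smoothed keeping the transversality. The resulting domain is $W_1$, and (i) follows from (\ref{eq:type}). \hfill$\Box$

\section{Convexity near an attaching sphere.}\label{sect:local}

This section is needed only when $\omega$ is not exact on $W$. In \cite{MNW}, a weak filling is improved by attaching a long collar. There is no room for such a collar inside $X$. However, Proposition \ref{propo:twist} makes room for one over a thin neighborhood of a submanifold of codimension $2$.

\begin{proposition}\label{propo:local}
Let $W_0$ be weakly convex, and let $\Delta$ be a core disk of dimension $k$, where $1\leq k\leq 2n-3$. Let $B$ be a contractible open neighborhood of $\Delta$. After moving $W_0$ and $\Delta$ by an isotopy with compact support in $B$, the domain $W_0$ is weakly convex for a contact form which, near $\partial\Delta$, is the restriction of a primitive of $\omega$ defined on $B$.
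\end{proposition}
\noindent{\bf Proof.}
Let $\gamma$ be a $1$-form with compact support in $B$ such that $\omega+s\,d\gamma$ is symplectic for $s\in[0,1]$. By Moser's argument it suffices to prove the conclusion for $\omega+d\gamma$. We will use this once.

Write $Y=\partial W_0$ and $S=\partial\Delta$. Let $(\alpha,\omega)$ be a dominated pair on $Y$, and let $J$ be a complex structure on $\xi=\ker\alpha$ tamed by $\omega$ and $d\alpha$. Let $R$ span $\ker(\omega|_{TY})$, with $\alpha(R)=1$. Choose a metric for which $J$ is orthogonal and $R$ is a unit normal of $\xi$. Choose also a vector field $v$ along $Y$ with $\omega(v,\cdot)=\alpha$ on $TY$. It points out of $W_0$.

\medskip\noindent\emph{Step 1: an almost complex submanifold.}
Let $P=S\times D^{2n-2-k}\subset Y\cap B$ be a submanifold of codimension $2$ in the attaching region. Call a subspace of $TY$ \emph{adapted} if it is the sum of $\R R$ and a complex hyperplane of $\xi$. By Lemma \ref{lem:frames}, $TP$ is homotopic to a field of adapted subspaces. The sphere $S$ has positive codimension in $P$. So, given $\epsilon>0$, Theorem \ref{thm:directed} allows us to assume, after an isotopy and after shrinking $P$, that $TP$ is $\epsilon$-close to adapted subspaces.

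For small $\epsilon$, the bundle $\xi_P=\xi\cap TP$ is invariant under a complex structure $J'$ on $\xi|_P$ that is close to $J$, and $J'$ is still tamed by $\omega$ and $d\alpha$. Hence the restrictions $\alpha_P$ and $\omega_P$ form a dominated pair on $P$. Let $\nu$ be the $\omega$-orthogonal of $\xi_P$ in $\xi$. It is a trivial plane bundle.

\medskip\noindent\emph{Step 2: splitting the symplectic form.}
Choose coordinates $(x,t,y)\in P\times\R\times\C$ near $P$ in which $W_0=\{t\leq 0\}$. We require that, along $P$, we have $\partial_t=v$, the $y$-plane is $\nu$, and $\omega|_\nu=d\lambda_0$. Put
$$\omega_1=\omega_P+d(t\alpha_P)+d\lambda_0.$$
At the points of $P$, the forms $\omega$ and $\omega_1$ agree except on pairs of vectors in $TP\times\nu$. On those pairs $\omega_1$ vanishes, while $\omega$ vanishes on $\xi_P\times\nu$ and on $R\times\nu$. Hence $|\omega_1-\omega|\leq C\epsilon$ along $P$, where $C$ does not depend on $P$ or $\epsilon$.

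The form $\omega_1-\omega$ restricts to zero on $P$. Its radial primitive $\gamma$ therefore satisfies $|\gamma|\leq(C\epsilon+o(1))\,r$, where $r$ is the distance to $P$. Cut $\gamma$ off at a small radius, and also near $\partial P$. We obtain a form $\omega+d\gamma$ that is $O(\epsilon)$-close to $\omega$ and equals $\omega_1$ near a slightly smaller $P$.

For small $\epsilon$ the linear path from $\omega$ to this form is symplectic. The new form still makes a dominated pair with $\alpha$, and it still tames $J'$. From now on we assume that $\omega=\omega_1$ near $P$.

\medskip\noindent\emph{Step 3: splitting the contact form.}
For $c>0$, put $\alpha_c=\alpha_P+c\lambda_0$ near $P$ in $Y$. It coincides with $\alpha$ at the points of $P$, since $\nu\subset\xi$. On $\xi|_P$ consider the quadratic form $w\mapsto d\alpha_c(w,J'w)$. The term coming from $d\alpha_P$ is positive definite on $\xi_P$. The term coming from $c\,d\lambda_0$ is non-negative and vanishes exactly on $\xi_P$, because $J'$ induces on $\xi/\xi_P\cong\nu$ the orientation given by $\omega$. So $d\alpha_c$ tames $J'$ for large $c$. The same then holds for every convex combination of $d\alpha$ and $d\alpha_c$.

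Let $\kappa(|y|)$ be a cut-off function that equals $1$ near $y=0$, has very small support, and has $|y|\,|\kappa'|$ very small. Multiply it by a fixed cut-off near $\partial P$, and consider $\alpha+\kappa(\alpha_c-\alpha)$. Since $\alpha_c-\alpha=O(|y|)$, this form is close to $\alpha$, and its differential is close to $(1-\kappa)\,d\alpha+\kappa\,d\alpha_c$. By openness it makes a dominated pair with $\omega$.

Divide this form by $c$ and shrink $P$ again. With $t_0=1/c$, we now have near $P$
\begin{equation}\label{eq:split}
\omega=\omega_P+d(t\alpha_P)+d\lambda_0,\qquad \alpha=t_0\alpha_P+\lambda_0.
\end{equation}

\medskip\noindent\emph{Step 4: a long collar over $P$.}
Let $\mu$ be a primitive of $\omega$ on $B$, and put $\beta=\mu|_P$. Choose a function $g:P\to[0,1]$ that is $1$ near $S$ and $0$ near $\partial P$. Choose a function $\chi$ on $\R$ that is $0$ on $(-\infty,1/2]$ and $1$ on $[3/4,\infty)$. For small $\epsilon'>0$ and large $T$, define on $Q=P\times[-\epsilon',2T]$
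$$\omega_Q=\omega_P+d(t\alpha_P),\qquad \lambda_Q=(t_0+t)\alpha_P+\chi(t/T)\,(\beta-t_0\alpha_P).$$
We claim that the following hold for large $T$. Here $\Omega=a\,\omega_Q+b\,d\lambda_Q$, with $a,b\geq 0$ and $a+b=1$.
\begin{itemize}
\item[(a)] $\Omega^{n-1}>0$ on $P\times[0,T]$.
\item[(b)] $(dt-sT\,dg)\wedge\lambda_Q\wedge\Omega^{n-2}>0$ along the graph $\{t=sTg\}$, for each $s\in[0,1]$.
\end{itemize}
Where $t\leq T/2$, we have $\Omega=a\,\omega_P+d\big((at+b(t_0+t))\alpha_P\big)$. Both inequalities then follow from the fact that $(\alpha_P,\omega_P)$ is dominated. Where $t\geq T/2$, put $t=Tt'$. The graphs become $\{t'=sg\}$, which do not depend on $T$. As $T\to\infty$, the forms $\lambda_Q/T$ and $\Omega/T$ converge uniformly on $P\times[1/2,1]$ to $t'\alpha_P$ and $d(t'\alpha_P)$. These limits satisfy both inequalities. This proves the claim, and we fix such a $T$.

Embed $Q$ in $B$ by $(x,t)\mapsto(x,h(t),0)$. Here $h'>0$, $h(t)=t$ for $t\leq 0$ and for small positive $t$, and $h(2T)$ is small. The induced form is $\omega_P+d(h(t)\alpha_P)$. Linear interpolation between $h(t)$ and $t$ joins it to $\omega_Q$ through symplectic forms. By Proposition \ref{propo:twist} and the neighborhood theorem, there is a symplectic embedding
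$$E:\big(Q\times D(\delta),\,\omega_Q+d\lambda_0\big)\to B$$
that agrees with our coordinates near $\{t\leq 0\}$ and sends $\{t>0\}$ to the complement of $W_0$.

\medskip\noindent\emph{Step 5: the new boundary.}
Let $\zeta(\rho)$ be a non-increasing function that is $1$ near $\rho=0$ and $0$ near $\partial D(\delta)$. In the image of $E$, push $Y$ along the $t$-direction to the hypersurface
$$Y'=\{F=0\},\qquad F=t-T\zeta(\rho)g(x).$$
This is achieved by an isotopy with compact support in $B$. Give $Y'$ the form $\tilde\lambda=\lambda_Q+\lambda_0$. By (\ref{eq:split}) it agrees with $\alpha$ where $t=0$, so it extends by $\alpha$ to all of $Y'$.

For $a+b=1$ we have $a\,\omega+b\,d\tilde\lambda=\Omega+d\lambda_0$. Writing $d_QF$ for the differential along $Q$, we get
$$dF\wedge\tilde\lambda\wedge(\Omega+d\lambda_0)^{n-1}
=\Big((n-1)\,d_QF\wedge\lambda_Q\wedge\Omega^{n-2}+\rho\,\frac{\partial F}{\partial\rho}\,\Omega^{n-1}\Big)\wedge d\lambda_0.$$
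Along $Y'$ the first term is positive, by (b) with $s=\zeta(\rho)$. The second is non-negative, by (a) and because $\partial F/\partial\rho\geq 0$. So the domain bounded by $Y'$ is weakly convex.

The isotopy carries $\partial\Delta$ to $S\times\{T\}\times\{0\}$. Near this set, $\tilde\lambda=\beta+t\alpha_P+\lambda_0$. The last expression is a primitive of $E^*\omega$ on all of $Q\times D(\delta)$, and it agrees with $E^*\mu$ on $P\times\{0\}\times\{0\}$. Hence it equals $E^*\mu+dV$ for some function $V$. Cutting off $V$ away from the new attaching sphere, we obtain the required primitive $\mu+dV$ on $B$. \hfill$\Box$

\section{Proof of the main results.}\label{sect:proof}

\subsection{Proof of Theorems \ref{thm:weak} and \ref{thm:exact}.}
By Vitali's covering theorem, there are finitely many disjoint round Darboux balls in $\Int W$ whose complement in $W$ has volume less than $\epsilon/2$. Shrink $W$ slightly into its interior, and take a decomposition of the smaller copy with handles of index at most $2n-3$.

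We may assume that the $0$-handles are exactly our Darboux balls. Indeed, $W$ is connected, so the number of $0$-handles can be made any positive integer by cancelling or creating pairs of $0$- and $1$-handles. Moreover, any two families of equally many disjoint balls in $\Int W$ are isotopic. The union of the balls is convex.

We attach the other handles one at a time. Suppose that the domain $W_0$ built so far is weakly convex, and let $\Delta$ be the next core disk. Choose a contractible neighborhood $B\subset\Int W$ of $\Delta$ of very small volume.

By Proposition \ref{propo:local}, after an isotopy in $B$ the contact form of $\partial W_0$ is, near $\partial\Delta$, the restriction of a primitive $\lambda$ defined on $B$. Since that restriction is a positive contact form, the Liouville field of $\lambda$ points transversely out of $W_0$ near $\partial\Delta$. So Proposition \ref{propo:handle} applies on a smaller neighborhood $B'$ of $\Delta$, and it gives a domain $W_1$.

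Use on $\partial W_1$ the form $\lambda+df$ inside $B'$, and the previous contact form outside $B'$. The two agree near $\partial B'$. Inside $B'$ the differential of the contact form is $\omega$, so the pair is dominated there as well. Thus $W_1$ is weakly convex.

All the isotopies are supported in $\Int W$, and they carry the remaining core disks along. After the last handle we have a weakly convex domain $W'\subset\Int W$ that is isotopic to $W$. It contains the Darboux balls except for their intersections with the sets $B$, whose total volume can be taken to be less than $\epsilon/2$. This proves Theorem \ref{thm:weak}.

For Theorem \ref{thm:exact}, the implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are clear. Assume (i). Since $H^2(W,\partial W;\R)=0$, the form $\omega$ is exact on $W$. Let $\lambda$ be any primitive. After adding an exact form, it is the standard radial primitive near each Darboux ball.

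Now run the same induction without Proposition \ref{propo:local}. At each stage the current domain is a Liouville domain for a form $\lambda+df$ defined on $W$. Proposition \ref{propo:handle} adds the next handle, and it changes the primitive by an exact form that vanishes near the current domain. This proves (iii) and the last assertion. \hfill$\Box$

\subsection{Proof of Corollaries \ref{coro:hyper}, \ref{coro:stein} and \ref{coro:caps}.}
Let $Y\subset\R^{2n}$ be a closed simply connected hypersurface. It splits $S^{2n}=\R^{2n}\cup\{\infty\}$ into a domain $W\subset\R^{2n}$ and a complementary domain $C$. By van Kampen's theorem both are simply connected. By excision,
$$H_2(W,Y)\cong H_2(S^{2n},C)\cong H_1(C)=0.$$
So $(W,Y)$ is $2$-connected, by the Hurewicz theorem. Apply Theorem \ref{thm:exact} to the standard primitive $\lambda_{st}$. The function $f$ extends from $W'$ to a compactly supported function on $\R^{2n}$. Hence $\partial W'$ is of restricted contact type, which proves Corollary \ref{coro:hyper}.

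For Corollary \ref{coro:stein}, let $W'$ and $f$ be obtained in the same way from the given domain $W$. Let $\mathbb B$ be a round ball containing $W'$ and the support of $f$ in its interior. Then $C=\mathbb B\setminus\Int W'$ is a Liouville cobordism from $\partial W'$ to the standard contact sphere.

Let $M$ be any Liouville filling of $\partial W'$. After rescaling $M$ and inserting a piece of symplectization, $M\cup C$ is a Liouville filling of the standard sphere. By the Eliashberg--Floer--McDuff theorem \cite{Mc91} it is diffeomorphic to a ball. Cap it with another ball, and let $\hat C$ be the union of $C$ with this cap. Alexander duality gives
$$\tilde H_i(M)\cong\tilde H^{2n-1-i}(\hat C)\cong\tilde H_i(W').$$
Now take $W=S^k\times D^{2n-k}$ with $n<k\leq 2n-3$. Every Liouville filling of the resulting boundary has $H_k\cong\Z$, so it is not Stein.

For Corollary \ref{coro:caps}, take a handle decomposition of $X$. Let $C$ be a thin neighborhood, of small volume, of the cores of the handles of index at most $2$. The closure $W$ of its complement is built from the duals of the other handles, which have index at most $2n-3$. So Theorem \ref{thm:weak} applies to $W$. The complement of $W'$ is isotopic to $C$, and its volume is less than $\Vol(C)+\epsilon$.

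If $\pi_1(X)=1$ and $H_2(X)\cong\Z$, take instead for $C$ a thin tubular neighborhood of an embedded sphere that generates $H_2(X)$. Then $W$ and $\partial W$ are simply connected, and $H_2(W,\partial W)\cong H_2(X,S^2)=0$. So Theorem \ref{thm:weak} applies again. \hfill$\Box$

\section{Final remarks.}\label{sect:remarks}

The bound on the index in Theorem \ref{thm:exact} cannot be raised.

\begin{proposition}
Let $n\geq 2$, and let $W$ be a tubular neighborhood of a hyperplane in $\C P^n$. Then $W$ has handles of index at most $2n-2$ and $\omega$ is exact on $\partial W$, but $W$ is not isotopic to a convex domain.
\end{proposition}
\noindent{\bf Proof.}
The first two claims hold because $W$ is a disk bundle over $\C P^{n-1}$ and $\partial W=S^{2n-1}$. Suppose that $W'$ is convex and isotopic to $W$, with primitive $\lambda$ near its boundary. The closure $C$ of its complement is a ball, so $H^2(C,\partial C;\R)=0$ and $\lambda$ extends to a primitive of $\omega$ on $C$. By Stokes' theorem,
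$$\int_C\omega^n=-\int_{\partial W'}\lambda\wedge(d\lambda)^{n-1}<0,$$
which is absurd. \hfill$\Box$

\medskip
The same computation shows that a spherical shell in $\R^{2n}$, which needs a handle of index $2n-1$, is not isotopic to a convex domain, although $\omega$ is exact on it.

We have not settled the case of handles of index $2n-2$ when $\omega$ is exact on all of $W$. Nor do we know whether the bound is sharp in Theorem \ref{thm:weak}. The simplest open case is the following.

\begin{question}
For $n\geq 3$, is the standard $S^{2n-2}\times S^1\subset\R^{2n}$ isotopic to a hypersurface of contact type?
\end{question}

It is easy to see where the method stops. In Section \ref{sect:handles} the cobordism $H$ needs a non-empty positive boundary, by Stokes' theorem. So its handles have index at most $2n-3$. One could try to gain one dimension by replacing the disk $D(\delta)$ with a neighborhood of the zero section of $T^*S^1$, and taking the product of $H$ with it. The attaching region would then contain the product of an overtwisted manifold and a circle with trivial monodromy. This is exactly the situation in which the parallel transport of \cite{Pr07} creates a plastikstufe. By \cite{Ni06}, it cannot occur in the boundary of a Liouville domain.

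\end{document}
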